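\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{claim}{Claim}

\begin{document}

\title[Universally defining finitely generated domains]{Universally defining integrally closed finitely generated domains in their fraction fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11U09, 12L12; Secondary 11E81, 11R34}
\keywords{Definability, Diophantine sets, finitely generated fields, valuation rings}

\begin{abstract}
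We prove that every integrally closed finitely generated domain of characteristic different from $2$ is defined in its fraction field by a universal formula of the ring language with parameters. This extends Koenigsmann's theorem on $\Z$ in $\Q$ to all dimensions, and applies for instance to $\Z[t_1,\dots,t_d]$. In fact, in any finitely generated field of characteristic different from $2$, the relation ``$x$ is integral over $\Z[y_1,\dots,y_n]$'' is universally definable. No such definition works in all finite extensions of a given infinite finitely generated field, although over a global field one formula works in all extensions of odd degree. We also give existential and universal definitions of the divisorial valuation rings of function fields in any number of variables over global fields of characteristic different from $2$.
\end{abstract}

\maketitle

\section{Introduction}

J.~Koenigsmann's theorem that $\Z$ is universally definable in $\Q$ \cite{Ko} has been extended to number fields by J.~Park \cite{Pa}, to global function fields of odd characteristic by K.~Eisentr\"ager and T.~Morrison \cite{EM}, and to all finitely generated subrings of global fields by N.~Daans \cite{Da}. These results concern rings of dimension one, as do the recent existential definitions in \cite{BB}, \cite{Fe} and \cite{PV}. In higher dimension there are the first-order definitions of P.~Dittmann and F.~Pop \cite{DP}, which use alternating quantifiers. Daans and Dittmann \cite{DD} gave universal definitions for coordinate rings of normal curves over global fields, such as $\Q[t]$. The problem of extending Koenigsmann's theorem to finitely generated rings of arbitrary dimension has remained, and to our knowledge it was open already for $\Z[t]$ in $\Q(t)$. We solve it for integrally closed domains of characteristic different from $2$.

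Formulas are in the ring language and may contain parameters, unless we say otherwise. A subset of $F^n$ is \emph{Diophantine} if an existential formula defines it, and \emph{universally definable} if its complement is Diophantine. If $F'/F$ is finite, then writing elements in a basis shows that a Diophantine subset of $F'^n$ meets $F^n$ in a Diophantine subset of $F^n$. We refer to this as \emph{descent}.

For a valuation $u$ on $F$, possibly trivial, $\cO_u$, $\cM_u$, $uF$ and $Fu$ denote its valuation ring, maximal ideal, value group and residue field. In any characteristic, $\Z[y]$ denotes the subring generated by a tuple $y$. The non-archimedean places of a global field are called finite. We take for granted basic valuation theory \cite{EP}, the basic theory of Pfister forms \cite{EKM}, and the classification of quaternion algebras over global fields.

\begin{thm}\label{main}
Let $R$ be an integrally closed finitely generated domain of characteristic different from $2$. Then $R$ is universally definable in its fraction field.
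\end{thm}

In positive characteristic, the case of dimension two can be deduced from \cite{DD} by Noether normalization. We do not treat domains which are not integrally closed. Nor do we treat characteristic $2$, since the Hasse principle of \cite{Ja} on which we rely requires $2$ to be invertible.

Theorem \ref{main} comes from a uniform statement. For a field $F$, let $V_{m,n}(F)$ be the set of $(x,y)\in F^m\times F^n$ for which there is a valuation $u$ on $F$ with
$$
x_1,\dots,x_m\in\cM_u\quad\mbox{and}\quad y_1,\dots,y_n\in\cO_u.
$$
By Chevalley's extension theorem, this says that the $x_i$ generate a proper ideal of $\Z[x,y]$. In particular the condition is insensitive to extensions of $F$.

\begin{thm}\label{main2}
Let $F$ be a finitely generated field of characteristic different from $2$. Then $V_{m,n}(F)$ is Diophantine for all $m,n$. Consequently the relation
$$
x\ \mbox{is integral over}\ \Z[y_1,\dots,y_n]
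$$
is universally definable in $F$.
\end{thm}

We obtain this by specialization from the following result on global fields.

\begin{thm}\label{odd}
Let $k$ be a global field of characteristic different from $2$. For all $m,n$ there is an existential formula $\psi(x,y)$ with parameters in $k$ which defines $V_{m,n}(L)$ in every finite extension $L$ of $k$ of odd degree.
\end{thm}

For example, one universal formula without parameters defines the ring of integers in all number fields of odd degree. Two negative results limit the uniformity which can be expected. The first shows that some restriction on the degree is needed in Theorem \ref{odd}, and the second that parameters are needed in Theorem \ref{main2}, even for $n=0$.

\begin{thm}\label{neg1}
Let $R$ be an infinite finitely generated domain with fraction field $F$. No existential or universal formula with parameters in $F$ defines the integral closure of $R$ in every finite extension of $F$.
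\end{thm}

\begin{thm}\label{neg2}
No universal formula without parameters defines $\Z$ in $\Q(t)$.
\end{thm}

For a single valuation ring we have both kinds of definition. If $F/k$ is finitely generated of transcendence degree $d\geq1$, a \emph{divisorial valuation} of $F/k$ is a nontrivial valuation $w$, trivial on $k$, such that $Fw$ has transcendence degree $d-1$ over $k$. Such a valuation is discrete.

\begin{thm}\label{div}
Let $k$ be a global field of characteristic different from $2$, let $F/k$ be finitely generated, and let $w$ be a divisorial valuation of $F/k$. Then $\cO_w$ is both Diophantine and universally definable in $F$.
\end{thm}

The case $d=1$ is due to R.~Miller and A.~Shlapentokh \cite{MS} for number fields, and to K.~J.~Becher, Daans and Dittmann \cite{BDD} for all global fields. Combining Theorem \ref{div} with \cite{DD} gives the following.

\begin{cor}\label{poly}
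Let $k$ be a global field of characteristic different from $2$. Then $k[t_1,\dots,t_d]$ is universally definable in $k(t_1,\dots,t_d)$ for every $d$.
\end{cor}

\section{Negative results}

\subsection{Proof of Theorem \ref{neg1}}
We use the passage to the algebraic closure from \cite{CDLM}. Let $\bar R$ be the integral closure of $R$ in $\bar F$. An existential formula holds of an element in $\bar F$ if and only if it holds in some finite extension of $F$ containing that element. So a formula as in the theorem would make $\bar R$ or its complement definable in $\bar F$, and one of them would be finite.

But $\bar R$ is infinite. Moreover $R$ is not a field, since a field which is finitely generated as a ring is finite. If $r\in R$ is a nonzero non-unit, then $1/r\notin\bar R$, and the infinite set $1/r+R$ is disjoint from $\bar R$. This is a contradiction.

\subsection{Proof of Theorem \ref{neg2}}
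Suppose that an existential formula $\eta(x)$ without parameters defines $\Q(t)\setminus\Z$. We may take it to assert the solvability of a system of equations over $\Z$. Choose a solution for $x=t$, and evaluate it at an integer $c$ which is not a pole of any of its coordinates. Then $\eta(c)$ holds in $\Q$, hence in $\Q(t)$, which is absurd.

\section{Proof of Theorem \ref{odd}}

Let $L$ be a global field of characteristic different from $2$ with no real place. For a quaternion algebra $H$ over $L$, let $\Delta(H)$ be its set of ramified places, and put
$$
\cO(H)=\bigcap_{\fp\in\Delta(H)}\cO_\fp\subset L,
$$
so that $\cO(H)=L$ if $H$ is split. When $\beta(1+4\alpha)\neq0$, write $H(\alpha,\beta)$ for the quaternion algebra $(1+4\alpha,\beta)$.

The next lemma goes back to B.~Poonen \cite{Po2}; see also \cite{Ko}, \cite{Pa} and \cite{Di}. We include a short proof by the method of R.~Cluckers, J.~Derakhshan, E.~Leenknegt and A.~Macintyre \cite{CDLM}, in which sums and products of residue classes cover the large residue fields and a fixed power takes care of the small ones.

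\begin{lem}\label{semilocal}
The relation $x\in\cO(H(\alpha,\beta))$ is defined by an existential formula in $x,\alpha,\beta$ which does not depend on $L$.
\end{lem}

\begin{proof}
Let $S$ be the set of reduced traces of the elements of $H$ of reduced norm $1$. Put $\ell=18!$ and $W=\{y\in L: y^{\ell+1}-y\in S-S\}$. We show that
$$
\cO(H)=\{y+s_1+s_2+s_3s_4:\ y\in W,\ s_1,\dots,s_4\in S\}.
$$
If $H$ is split, then $S=L$ and this is clear. Assume that $H$ is not split. An element of norm $1$ in a local division algebra is integral, so $S\subset\cO(H)$. As $\cO(H)$ is integrally closed, also $W\subset\cO(H)$.

For $\fp\in\Delta(H)$ with residue field $\F_q$, let $U_\fp$ be the set of $s\in\F_q$ such that $Y^2-sY+1$ is irreducible. At least $q-1$ elements of $\F_{q^2}\setminus\F_q$ have norm $1$, so $|U_\fp|\geq(q-1)/2$. Let $S_0$ be the set of $s\in\cO(H)$ whose residue lies in $U_\fp$ for every $\fp\in\Delta(H)$. For such $s$, the field $L[Y]/(Y^2-sY+1)$ splits $H$ at every place, and hence embeds in $H$. Thus $S_0\subset S$.

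If $q\geq23$, every element of $\F_q$ has the form $s_1+s_2+s_3s_4$ with $s_i\in U=U_\fp$. Indeed, we can count the representations with additive characters, as in \cite{Sa}. For a nontrivial character $\chi$ one has $|\sum_{s,s'\in U}\chi(ss')|\leq\sqrt q\,|U|$ by Cauchy--Schwarz, and $\sum_\chi|\sum_{s\in U}\chi(s)|^2=q|U|$. So the number of representations is at least $|U|^4/q-\sqrt q\,|U|^2$. This is positive because $|U|^4>q^3$.

Let $x\in\cO(H)$. At each $\fp\in\Delta(H)$ write its residue as $\bar y+\bar s_1+\bar s_2+\bar s_3\bar s_4$ with $\bar s_i\in U_\fp$, taking $\bar y=0$ if $q\geq23$. By weak approximation, lift these residues to $y\in\cO(H)$ and $s_2,s_3,s_4\in S_0$. Then $s_1=x-y-s_2-s_3s_4$ lies in $S_0$. Since $q-1$ divides $\ell$ when $q<23$, the element $y^{\ell+1}-y$ has residue $0$ at every $\fp\in\Delta(H)$. It is therefore the difference of the elements $s_1+y^{\ell+1}-y$ and $s_1$ of $S_0$, and $y\in W$.
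\end{proof}

We turn to the theorem. If $-1$ is not a square in $k$, it is not a square in any extension $L$ of odd degree, and descent from $L(\sqrt{-1})$ to $L$ is uniform in $L$. So we may assume that $\sqrt{-1}\in k$.

The use of reciprocity below is modelled on \cite{Ko} and \cite{Da}. Let $v_1,v_2$ be distinct finite places of $k$, and let $Q$ be the quaternion algebra over $k$ ramified exactly at $v_1$ and $v_2$. Choose $e_j\in k$ with a pole at $v_j$ and at no other finite place, which is possible because class groups are finite. Let $\psi_{v_1,v_2}(x,y)$ say that there are algebras $H=H(\alpha,\beta)$ and $H'=H(\alpha',\beta')$ over $L$ such that, with $A=\cO(H)+\cO(H')$,
\begin{enumerate}
\item[(i)] $H\otimes_LH'\cong M_2(Q\otimes_kL)$,
\item[(ii)] $e_2\in\cO(H)$ and $e_1\in\cO(H')$,
\item[(iii)] $\alpha,\beta,y_1,\dots,y_n\in A$ and $x_1,\dots,x_m\in\beta(1+4\alpha)A$.
\end{enumerate}
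Condition (i) asserts the existence of a matrix satisfying certain equations. So, by Lemma \ref{semilocal}, $\psi_{v_1,v_2}$ is an existential formula independent of $L$.

\begin{claim}
Let $[L:k]$ be odd. Then $\psi_{v_1,v_2}(x,y)$ holds in $L$ if and only if there is a finite place $\fp$ of $L$, not above $v_1$ or $v_2$, with all $x_i\in\cM_\fp$ and all $y_j\in\cO_\fp$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\Delta_j$ be the set of places of $L$ above $v_j$ of odd local degree. The local degrees add up to $[L:k]$, so $|\Delta_j|$ is odd. Also $\Delta(Q\otimes_kL)=\Delta_1\cup\Delta_2$.

Suppose that (i)--(iii) hold. By (ii), $H$ is split above $v_2$ and $H'$ is split above $v_1$. By (i), the places of $\Delta(H)$ above $v_1$ are then exactly those in $\Delta_1$. Since $|\Delta(H)|$ is even, there is $\fp\in\Delta(H)$ lying above neither $v_1$ nor $v_2$. By (i) again $\fp\in\Delta(H')$, so $A\subset\cO_\fp$. If $\beta(1+4\alpha)$ were a unit at $\fp$, then $Y^2+Y-\alpha$ would define an unramified algebra at $\fp$, the unit $\beta$ would be a norm from it, and $H$ would split at $\fp$. Hence $\beta(1+4\alpha)\in\cM_\fp$, and $\fp$ is as required.

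Conversely, given $\fp$, take $H$ and $H'$ with
$$
\Delta(H)=\Delta_1\cup\{\fp\},\qquad\Delta(H')=\Delta_2\cup\{\fp\}.
$$
Then (i) and (ii) hold, and $A=\cO_\fp$ by weak approximation. Choose $\alpha\in\cO(H)$ such that $Y^2+Y-\alpha$ is irreducible modulo every place of $\Delta(H)$. Then $L(\sqrt{1+4\alpha})$ embeds in $H$, so $H\cong H(\alpha,\beta)$ for some $\beta$. At $\fp$ the element $1+4\alpha$ is a unit, and $\beta$ has odd valuation, not being a norm from the unramified quadratic extension. Multiplying $\beta$ by a square, we make it a uniformizer at $\fp$. Now (iii) holds.
\end{proof}

Take four distinct finite places $v_1,\dots,v_4$ of $k$, and let $\psi$ be $\psi_{v_1,v_2}\vee\psi_{v_3,v_4}$. By the claim, $\psi(x,y)$ holds in $L$ if and only if some finite place witnesses $(x,y)\in V_{m,n}(L)$. If the trivial valuation is a witness, then all $x_i$ vanish and almost every finite place is a witness too. This proves Theorem \ref{odd}.

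\section{Proof of Theorem \ref{div} and Corollary \ref{poly}}\label{sec-div}

In this section and the next, $k$ is a global field of characteristic different from $2$, and $F/k$ is finitely generated of transcendence degree $d\geq1$. Call $F/k$ \emph{prepared} if it is regular, $\sqrt{-1}\in k$, and there is a set $\cC\subset k^\times$, Diophantine in $F$, which contains elements arbitrarily close to $0$ simultaneously at any finite set of finite places. Elliptic curves are a standard source of such sets; see \cite{Po1} and \cite{BDD}.

\begin{lem}\label{prep}
For every sufficiently large finite extension $k'$ of $k$, the extension $Fk'/k'$ is prepared.
\end{lem}

\begin{proof}
Write $F\bar k=\bar k(X)$ for a variety $X$ over $\bar k$. For large $k'$, the variety $X$ is defined over $k'$ and $Fk'=k'(X)$, which is regular over $k'$.

There are infinitely many isogeny classes of elliptic curves over $\bar k$, and only finitely many of them occur as quotients of the Albanese variety of $X$. Choose $E$ outside these classes, with a Weierstrass equation. Then $E(F\bar k)=E(\bar k)$. Since $\bar k$ is not algebraic over a finite field, $E(\bar k)$ contains a point $P$ of infinite order \cite{FrJ}. Let $k'$ be so large that $\sqrt{-1}$, $E$ and $P$ are defined over it. Then $E(Fk')=E(k')$. Let $\cC$ be the set of inverses of the nonzero $x$-coordinates of points of $E(Fk')$. For each finite place $v$ the group $E(k'_v)$ is profinite, so $n!P$ tends to the origin and $1/x(n!P)$ tends to $0$.
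\end{proof}

\begin{lem}\label{oddbasis}
Every finitely generated extension of an algebraically closed field has a separating transcendence basis over which it has odd degree.
\end{lem}

\begin{proof}
We may assume that it is the function field of an irreducible projective hypersurface $X:\Phi=0$ of degree $r\geq2$. The points $z$ for which $\sum z_i\,\partial\Phi/\partial X_i$ is the zero polynomial form a proper linear subspace $\Lambda$, and $X\not\subset\Lambda$. Projection from a point outside $X\cup\Lambda$ is separable of degree $r$ on $X$. Projection from a smooth point of $X\setminus\Lambda$ is separable of degree $r-1$. One of these degrees is odd.
\end{proof}

For $f\in(F^\times)^d$, let $N(f)$ be the set of valuations $u$ on $F$, up to equivalence, which are trivial on $k$ and satisfy the following two conditions:
\begin{itemize}
\item $0<u(f_1)\ll\dots\ll u(f_d)$, where $\gamma\ll\gamma'$ means that $r\gamma<\gamma'$ for all integers $r$;
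\item the index $(uF:\sum\Z u(f_i))$ and the degree $[Fu:k]$ are finite and odd.
\end{itemize}
This definition and the next lemma also make sense for $d=0$.

\begin{lem}\label{parity}
If $N(f)\neq\emptyset$, then $f$ is a transcendence basis of $F/k$. If $f$ is a transcendence basis, then $N(f)$ is finite and
$$
|N(f)|\equiv[F:k(f)]\pmod 2.
$$
\end{lem}

\begin{proof}
The first condition gives distinct values to distinct monomials in $f$, so $f$ is algebraically independent. For a transcendence basis $f$, that condition says that $u$ extends the lexicographic valuation of $k(f)$, which has value group $\sum\Z u(f_i)$ and residue field $k$. Summing over its finitely many extensions, we have
$$
[F:k(f)]=\sum_u\delta_u\cdot\Bigl(uF:\sum\Z u(f_i)\Bigr)\cdot[Fu:k].
$$
By Ostrowski's lemma the defect $\delta_u$ is a power of the characteristic exponent of $k$, hence odd. So the odd terms are those with $u\in N(f)$.
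\end{proof}

Assume now that $F/k$ is prepared. Fix a quaternion algebra $Q=(a,b)$ over $k$ ramified at exactly two finite places, both of odd residue characteristic. Note that $-a$ is not a square in $F$. For $f\in(F^\times)^d$ let $q_f$ be the Pfister form $\pf{a,b,f_1,\dots,f_d}$, and put
$$
T(f)=\bigl\{x\in F:\ q_f\mbox{ is isotropic over }F(\sqrt{a+c^2x^2})\mbox{ for some }c\in\cC\bigr\}.
$$
Pfister forms were introduced into definability questions by Pop \cite{Pop}, and sets of this kind appear in \cite{Di2}, \cite{DP}, \cite{MS} and \cite{BDD}. For $g\in(F^\times)^d$ put
$$
I(g)=\bigcup_{\epsilon\in\cC\setminus\{g_1,\dots,g_d\}}T(1-\epsilon/g_1,\dots,1-\epsilon/g_d).
$$
For $e\neq0$, a quadratic form $q$ is isotropic over $F(\sqrt e)$ if and only if there are vectors $z,z'$ over $F$, orthogonal for $q$ and not both zero, with $q(z)+eq(z')=0$. This holds whether or not $e$ is a square. Hence the relations $x\in T(f)$ and $x\in I(g)$ are Diophantine in all their variables.

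\begin{lem}\label{sound}
\begin{enumerate}
\item[(a)] Let $u$ be a valuation on $F$, trivial on $k$, such that $[Fu:k]$ is odd and $u(f_1),\dots,u(f_d)$ are linearly independent in $uF/2uF$. Then $T(f)\subset\cO_u$.
\item[(b)] If $u\in N(g)$, then $I(g)\subset\cO_u$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $F^h$ be the henselization at $u$. The form $\pf{a,b}$ is anisotropic over $k$, hence over $Fu$ by Springer's theorem. So at a nonzero vector over $F^h$ it takes a nonzero value, whose valuation lies in $2uF$. The form $q_f$ is an orthogonal sum of $2^d$ multiples of $\pf{a,b}$, and the valuations of the multipliers are distinct modulo $2uF$. Therefore $q_f$ is anisotropic over $F^h$. If $u(x)<0$ and $c\in\cC$, then $a+c^2x^2$ is a square in $F^h$ by Hensel's lemma. Thus $x\notin T(f)$.

(b) The $u(g_i)$ freely generate a subgroup of odd index, so they are independent modulo $2uF$. Since $u(1-\epsilon/g_i)=-u(g_i)$, part (a) applies.
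\end{proof}

To produce elements of $T(f)$ we use Galois cohomology with coefficients in $\Z/2$. We write $(f)$ for the Kummer class of $f$, and denote cup products by juxtaposition. By Voevodsky's theorem \cite{Vo}, the form $\pf{f_1,\dots,f_r}$ is isotropic if $(f_1)\cdots(f_r)=0$; see \cite[Fact 16.2]{EKM}. For a place $v$ of $k$, let $F_v$ be the fraction field of $F\otimes_kk_v$. We need the following theorem of U.~Jannsen.

\begin{thm}[{\cite[Theorem 0.1]{Ja}}]\label{jannsen}
Let $k$ be a global field of characteristic different from $2$, and let $F/k$ be a regular finitely generated extension of transcendence degree $d$. Then the restriction map
$$
H^{d+2}(F,\Z/2)\to\prod_vH^{d+2}(F_v,\Z/2),
$$
where $v$ runs over all places of $k$, is injective.
\end{thm}

\begin{lem}\label{crit}
Let $x\in F$, $c\in\cC$ and $h=1+c^2x^2/a$. If the class $(h)(b)(f_1)\cdots(f_d)$ vanishes over $F_v$ for both $v\in\Delta(Q)$, then $x\in T(f)$.
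\end{lem}

\begin{proof}
Let $F'=F(\sqrt{ah})$, and let $k'$ be the algebraic closure of $k$ in $F'$. Then $F'/k'$ is regular. Over $F'$ we have $(a)=(h)$, so
$$
\sigma:=(a)(b)(f_1)\cdots(f_d)=(h)(b)(f_1)\cdots(f_d).
$$
Let $v'$ be a place of $k'$ above $v$. The field $F'_{v'}$ contains $F_v$. If $v\in\Delta(Q)$, then $\sigma$ vanishes over $F'_{v'}$ by hypothesis. Otherwise it vanishes because $(a)(b)=0$ over $k_v$. By Theorem \ref{jannsen}, $\sigma=0$ over $F'$, so $q_f$ is isotropic over $F'$.
\end{proof}

\begin{lem}\label{complete}
Let $t$ be a transcendence basis of $F/k$. Let $P_1,\dots,P_d\in k[X]$ be monic of odd degree $2s+1$, and put
$$
g_i=\frac{P_i(t_i)}{(t_i^2-b)^s}\qquad(1\leq i\leq d).
$$
\begin{enumerate}
\item[(a)] We have $g_i-t_i\in T(f)$ for all $i$ and all $f\in(F^\times)^d$.
\item[(b)] Let $D\in k[t]$ be invertible modulo $(P_1(t_1),\dots,P_d(t_d))$. Then every element of $F$ which is integral over $k[t][1/D]$ lies in $I(g)$.
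\end{enumerate}
\end{lem}

\begin{proof}
Fix $v\in\Delta(Q)$. In each case we verify the hypothesis of Lemma \ref{crit} at $v$ for all $c$, and in (b) all $\epsilon$, sufficiently small at $v$. This suffices, as $\cC$ has elements which are small at both places. By a seminorm on a $k_v$-algebra we mean a multiplicative seminorm extending the absolute value of $k_v$. We shall apply Proposition \ref{cup} of the appendix to subalgebras of $F_v$, after inverting the finitely many elements which occur in the symbols.

(a) Let $x=g_i-t_i$. Then $x=P(t_i)/(t_i^2-b)^s$ with $\deg P\leq2s$. Consider a seminorm on $k_v[t_i,(t_i^2-b)^{-1}]$ with $|t_i^2/b-1|\geq1$. Then $|t_i^2-b|\geq\max(|b|,|t_i|^2)$, so $|x|$ is bounded by a constant independent of the seminorm. Hence, if $c$ is small, every seminorm satisfies $|h-1|<1$ or $|t_i^2/b-1|<1$. Proposition \ref{cup} gives $(h)(b)=(h)(t_i^2/b)=0$ over $F_v$.

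(b) Let $x$ be integral over $k[t][1/D]$. Consider seminorms on the $k_v$-algebra generated by $x$, $1/D$, the $t_i$ and the $(t_i^2-b)^{-1}$. Let $\rho>1$ exceed $|b|$ and the absolute values of the coefficients of the $P_i$. If $|t_i|>\rho$, then $|g_i|=|t_i|>1$. So if all $|g_i|\leq\delta\leq1$, we have
$$
|t_i|\leq\rho\quad\mbox{and}\quad|P_i(t_i)|\leq\delta\rho^{2s}\quad\mbox{for all }i.
$$
Write $1=DD'+\sum A_iP_i(t_i)$ in $k[t]$. Fix $\delta>0$ so small that these inequalities force $|\sum A_iP_i(t_i)|<1$. They then give $|1/D|=|D'|$, which is bounded. The integral equation for $x$ now yields a constant $\kappa$ such that $\max_i|g_i|\leq\delta$ implies $|x|\leq\kappa$.

Let $|\epsilon|\leq\delta$ and $|c|^2\kappa^2<|a|$, and put $f_i=1-\epsilon/g_i$. For each seminorm, either some $|g_i|>\delta$, and then $|f_i-1|<1$, or else $|h-1|<1$. Proposition \ref{cup} gives $(h)(f_1)\cdots(f_d)=0$ over $F_v$.
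\end{proof}

\begin{proof}[Proof of Theorem \ref{div}]
Extend $w$ to $F\bar k$. The extension is the valuation of a prime divisor $Z$ on a smooth variety $X$ over $\bar k$. Apply Lemma \ref{oddbasis} to $\bar k(Z)$, and choose a finite extension of $k$ over which $X$, $Z$ and the resulting basis are defined. By Lemma \ref{prep} and descent, we may thus assume that $F/k$ is prepared and that there are $t_1,\dots,t_{d-1}\in\cO_w$ whose residues form a transcendence basis of $Fw/k$ with $[Fw:k(\bar t_1,\dots,\bar t_{d-1})]$ odd.

Let $\pi$ be a uniformizer of $w$. Then $t=(t_1,\dots,t_{d-1},\pi)$ is a transcendence basis of $F/k$. Let $\Sigma_\pi$ be the finite set of extensions to $F$ of the $\pi$-adic valuation of $k(t)$; it contains $w$. Let $A_\pi$ be the intersection of their valuation rings, which is the integral closure of $k[t]_{(\pi)}$ in $F$. Consider the Diophantine set
$$
I_\pi=\bigcup_{c\in\cC^{d-1}}I(t_1-c_1,\dots,t_{d-1}-c_{d-1},\pi).
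$$
We show that $A_\pi\subset I_\pi\subset\cO_w$.

An element of $A_\pi$ is integral over $k[t][1/D]$ for some $D$ not divisible by $\pi$. As $\cC$ is infinite, there is $c\in\cC^{d-1}$ with $D(c,0)\neq0$. Lemma \ref{complete}(b), with $s=0$, gives the first inclusion. For the second, let $c\in\cC^{d-1}$. By Lemma \ref{parity} there is a valuation on $Fw$ belonging to $N(\bar t_1-c_1,\dots,\bar t_{d-1}-c_{d-1})$. Its composite $u$ with $w$ belongs to $N(t_1-c_1,\dots,t_{d-1}-c_{d-1},\pi)$, and $\cO_u\subset\cO_w$. Now apply Lemma \ref{sound}(b).

Choose a second uniformizer $\pi'$ of $w$ which is a unit at the other members of $\Sigma_\pi$. Then $\Sigma_\pi\cap\Sigma_{\pi'}=\{w\}$, so $A_\pi+A_{\pi'}=\cO_w$ by weak approximation. Therefore $\cO_w=I_\pi+I_{\pi'}$ is Diophantine. Its complement is $\{x:\exists z\in\cO_w\ (\pi zx=1)\}$, which is Diophantine as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{poly}]
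The case $d=1$ is contained in the main theorem of \cite{DD}. We proceed by induction, for all $k$ at once. Let $d\geq2$ and $F=k(t)$. By descent we may assume that $F/k$ is prepared.

For $c\in k$ let $\cO_{i,c}$ be the valuation ring of the divisor $t_i=c$. By Theorem \ref{div}, $\cO_{i,0}$ has an existential definition with parameters in $k[t]$. Substituting $t_i-c$ for $t_i$ in the parameters gives a definition of $\cO_{i,c}$ which is uniform in $c$. The residue field is the rational function field in the other variables. By induction, its non-polynomial elements are defined by the solvability of a system of equations. We can require that system to be solvable in $\cO_{i,c}$ modulo $(t_i-c)\cO_{i,c}$. Hence the following condition on $x$ is Diophantine: for some $i$ and some $c\in\cC$, we have $x\in\cO_{i,c}$ and the residue of $x$ is not a polynomial.

No polynomial satisfies this condition. Conversely, let $x=P/P'$ be in lowest terms, with $P'$ involving $t_j$, and choose $i\neq j$. There is an identity $AP+A'P'=D$ in $k[t]$, where $D\neq0$ does not involve $t_j$. For all but finitely many $c$, the substitution $t_i=c$ kills neither $D$ nor the leading coefficient of $P'$ with respect to $t_j$. For such $c$ the specialization of $P'$ does not divide that of $P$. Since $\cC$ is infinite, $x$ satisfies the condition.
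\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}

Theorem \ref{main2} is trivial for finite fields, and for global fields it is contained in Theorem \ref{odd}. So let $F/k$ be as in Section \ref{sec-div}. Apply Lemma \ref{oddbasis} to $F\bar k$ and choose a primitive element. By Lemma \ref{prep} and descent, we may assume that $F/k$ is prepared and that
$$
F=k(t_1,\dots,t_d,\xi),
$$
where the minimal polynomial $G(t,Y)$ of $\xi$ over $k(t)$ lies in $k[t][Y]$, is separable, and has odd degree.

Call $g\in(F^\times)^d$ \emph{admissible} if
$$
g_i-t_i\in T(g)\cap T(t)\qquad(1\leq i\leq d).
$$
This is a Diophantine condition on $g$. The next lemma is the main point of the proof: the condition forces $g$ to have a zero of odd degree.

\begin{lem}\label{adm}
If $g$ is admissible, then $N(g)\neq\emptyset$.
\end{lem}

\begin{proof}
Write $t^{-1}$ and $g^{-1}$ for the tuples of inverses. Let $u\in N(t^{-1})$. By Lemma \ref{sound}(a) we have $T(t)\subset\cO_u$, so
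$$
u(g_i-t_i)\geq0>u(t_i).
$$
Thus $u(g_i)=u(t_i)$ for all $i$, and $u\in N(g^{-1})$. The same argument with $g$ and $t$ exchanged shows that $N(g^{-1})=N(t^{-1})$.

We now use Lemma \ref{parity} three times. Since $[F:k(t)]$ is odd, $|N(t^{-1})|$ is odd. Hence $g$ is a transcendence basis and $[F:k(g)]$ is odd. Hence $|N(g)|$ is odd.
\end{proof}

The tuples $g$ of Lemma \ref{complete} are admissible, by part (a) of that lemma. We show next that their zeros approximate any given point.

\begin{lem}\label{approx}
Let $B=k[t,\xi][1/D]$ with $0\neq D\in k[t]$, and let $\Sigma\subset B$ be finite. Let $|\cdot|$ be an absolute value on $\bar k$ extending a finite place of $k$, and let $\phi_0:B\to\bar k$ be a $k$-homomorphism. Then there are monic $P_1,\dots,P_d\in k[X]$ of the same odd degree such that
\begin{enumerate}
\item[(a)] $D$ is invertible in $k[t]/(P_1(t_1),\dots,P_d(t_d))$,
\item[(b)] $B/(P_1(t_1),\dots,P_d(t_d))$ is a field of odd degree over $k$,
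\item[(c)] some $k$-homomorphism $\phi:B\to\bar k$ kills all $P_i(t_i)$ and satisfies $|\phi(z)-\phi_0(z)|<1$ for all $z\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an odd $r$ and monic $P_i^0\in k[X]$ of degree $r$ with $P_i^0(\phi_0(t_i))=0$. Identify $d$-tuples $P$ of monic polynomials of degree $r$ with points of $k^{dr}$. Suppose that $P$ is close to $P^0$. By continuity of roots, applied first to the $P_i$ and then to the monic polynomial $G$, there is a $k$-homomorphism $\phi:k[t,\xi]\to\bar k$ which kills the $P_i(t_i)$ and is close to $\phi_0$ on $t$ and $\xi$. If it is close enough, then $\phi(D)\neq0$ and (c) holds.

The algebra $L_P=k[t,\xi]/(P_1(t_1),\dots,P_d(t_d))$ is free of rank $\deg_YG$ over $k[t]/(P_1(t_1),\dots,P_d(t_d))$, and so has odd dimension $r^d\deg_YG$ over $k$. If $L_P$ is a field, then so is this subalgebra, and $\phi(D)\neq0$ gives (a) and (b). It remains to show that the set $\cH$ of those $P$ for which $L_P$ is a field is dense in $k^{dr}$.

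Let the coefficients $z=(z_{ij})$ of the $P_i$ be indeterminates, and put
$$
\mathcal B=k[t,\xi][z]/(P_1(t_1),\dots,P_d(t_d)).
$$
This is a free $k[z]$-module of finite rank, whose fibres are the $L_P$. Eliminating the constant coefficients of the $P_i$, we see that $\mathcal B$ is a polynomial ring over $k[t,\xi]$, hence a domain. Its fraction field is separable over $k(z)$, because the $t_i$ are roots of generic polynomials and $\xi$ is separable over $k(t)$. Taking a primitive element, we find that $\cH$ contains a separable Hilbert subset of $k^{dr}$.

Density follows by a familiar trick. Fix $\lambda\in k^\times$. For each choice of signs, the set of $z\in(k^\times)^{dr}$ with $P^0+\lambda(z_{ij}^{\pm1})\in\cH$ also contains a separable Hilbert set. Global fields are Hilbertian \cite[Chapter 13]{FJ}, so these finitely many sets have a common point. For one choice of signs all $|z_{ij}^{\pm1}|\leq1$, which gives a point of $\cH$ within $|\lambda|$ of $P^0$.
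\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Write the formula $\psi(x,y)$ of Theorem \ref{odd} in the form
$$
\exists z\ \bigl(\Psi_1(x,y,z)=\dots=\Psi_r(x,y,z)=0\bigr),
$$
where the $\Psi_l$ are polynomials over $k$. Put $M(g)=g_1I(g)+\dots+g_dI(g)$. Let $\Theta(x,y)$ say that there are an admissible $g$ and a tuple $z$ such that
\begin{itemize}
\item all coordinates of $x$, $y$ and $z$ lie in $I(g)$, and
\item $\Psi_l(x,y,z)\in M(g)$ for all $l$.
\end{itemize}
This is an existential formula. We show that it defines $V_{m,n}(F)$.

Suppose that $\Theta(x,y)$ holds. By Lemma \ref{adm} there is $u\in N(g)$. By Lemma \ref{sound}(b) we have $I(g)\subset\cO_u$, and hence $M(g)\subset\cM_u$. So the residues $\bar x,\bar y$ satisfy $\psi$ in $Fu$. As $[Fu:k]$ is odd, Theorem \ref{odd} gives $(\bar x,\bar y)\in V_{m,n}(Fu)$. Composing $u$ with a valuation of $Fu$ which witnesses this, we get $(x,y)\in V_{m,n}(F)$.

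Conversely, let $(x,y)\in V_{m,n}(F)$. The $x_i$ lie in a maximal ideal of $\Z[x,y]$, whose residue field is finite, say of characteristic $p$. The resulting map $\Z[x,y]\to\bar\F_p$ extends to a place of $\bar F$ with residue field $\bar\F_p$. Let $w$ be its valuation, so that $x_i\in\cM_w$ and $y_j\in\cO_w$. Since $k$ does not embed in $\bar\F_p$, the restriction of $w$ to $k$ is a finite place. Let $|\cdot|$ be an absolute value corresponding to the restriction of $w$ to $\bar k$.

Choose a nonzero $D\in k[t]$, divisible by every $t_i^2-b$, such that $B=k[t,\xi][1/D]$ contains the $x_i$ and the $y_j$. The theory of algebraically closed nontrivially valued fields is model complete \cite{Ro}, so $(\bar k,w)$ is existentially closed in $(\bar F,w)$. Hence there is a $k$-homomorphism $\phi_0:B\to\bar k$ with
$$
|\phi_0(x_i)|<1\quad\mbox{and}\quad|\phi_0(y_j)|\leq1\quad\mbox{for all }i,j.
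$$
Apply Lemma \ref{approx} with $\Sigma$ the set of the $x_i$ and $y_j$. We obtain $P_1,\dots,P_d$ and a homomorphism $\phi$ which satisfies the same inequalities. It embeds the field $L=B/(P_1(t_1),\dots,P_d(t_d))$ in $\bar k$. So the images of $x$ and $y$ in $L$ form a point of $V_{m,n}(L)$. As $[L:k]$ is odd, they satisfy $\psi$ in $L$. Lift a witness to a tuple $z$ in $B$.

Let $g$ be attached to the $P_i$ as in Lemma \ref{complete}. By that lemma $g$ is admissible and $B\subset I(g)$. Since the $t_i^2-b$ are units of $B$, the kernel of $B\to L$ is $g_1B+\dots+g_dB$, and this is contained in $M(g)$. Thus $g$ and $z$ witness $\Theta(x,y)$.

Finally, the integral closure of $\Z[y]$ in $F$ is the intersection of the valuation rings containing $y$. So an element $x$ is not integral over $\Z[y]$ if and only if $x\neq0$ and $(1/x,y)\in V_{1,n}(F)$.
\end{proof}

Theorem \ref{main} follows on taking $F$ to be the fraction field of $R$ and $y_1,\dots,y_n$ to be generators of $R$.

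\section{Appendix: Vanishing of symbols over local fields}

The proposition below rests on the classical observation of Lusternik and Schnirelmann that a cup product vanishes if its factors vanish on the members of an open cover. We apply it on Berkovich spaces, using the following case of the comparison theorem \cite[\S7.5]{Be}. If $K$ is a complete non-archimedean field of residue characteristic different from $2$, and $X$ is a $K$-scheme of finite type, then the natural map
$$
H^*_{\mathrm{et}}(X,\Z/2)\to H^*_{\mathrm{et}}(X^{\mathrm{an}},\Z/2)
$$
is an isomorphism. Being a pull-back, this map respects cup products.

\begin{prop}\label{cup}
Let $K$ be a non-archimedean local field of odd residue characteristic, let $A$ be a finitely generated $K$-algebra, and let $h_0,\dots,h_r\in A^\times$. Suppose that for every multiplicative seminorm on $A$ extending the absolute value of $K$ there is an $i$ with $|h_i-1|<1$. Then
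$$
(h_0)\cdots(h_r)=0\quad\mbox{in }H^{r+1}_{\mathrm{et}}(\operatorname{Spec}A,\Z/2),
$$
and hence also over every field containing $A$.
\end{prop}

\begin{proof}
Let $X=\operatorname{Spec}A$. The points of $X^{\mathrm{an}}$ are the seminorms in the statement, so the open sets $W_i=\{|h_i-1|<1\}$ cover $X^{\mathrm{an}}$. The binomial series for the square root has coefficients in $\Z[1/2]$, and therefore defines an analytic square root of $h_i$ on $W_i$. So the class $(h_i)$ restricts to zero on $W_i$. It thus lifts to a class with supports in the closed set $Z_i=X^{\mathrm{an}}\setminus W_i$. The product of these lifts has supports in $Z_0\cap\dots\cap Z_r=\emptyset$, and is zero. Hence $(h_0)\cdots(h_r)$ vanishes on $X^{\mathrm{an}}$, and by the comparison theorem it vanishes on $X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDD} K.~J.~Becher, N.~Daans and P.~Dittmann, \emph{Uniform existential definitions of valuations in function fields in one variable}, arXiv:2311.06044.

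\bibitem{Be} V.~G.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem{BB} M.~Bhargava and A.~Burungale, \emph{A Diophantine definition of $\Z$ in $\Q$}, arXiv:2611.16130.

\bibitem{CDLM} R.~Cluckers, J.~Derakhshan, E.~Leenknegt and A.~Macintyre, \emph{Uniformly defining valuation rings in Henselian valued fields with finite or pseudo-finite residue fields}, Ann. Pure Appl. Logic 164 (2013).

\bibitem{Da} N.~Daans, \emph{Universally defining finitely generated subrings of global fields}, Doc. Math. 26 (2021).

\bibitem{DD} N.~Daans and P.~Dittmann, \emph{Universally defining subrings in function fields}, J. reine angew. Math. (2026), arXiv:2404.02749.

\bibitem{Di} P.~Dittmann, \emph{Irreducibility of polynomials over global fields is diophantine}, Compos. Math. 154 (2018).

\bibitem{Di2} P.~Dittmann, \emph{Defining subrings in finitely generated fields of all characteristics}, arXiv:1810.09333.

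\bibitem{DP} P.~Dittmann and F.~Pop, \emph{Characterizing finitely generated fields by a single field axiom}, Ann. of Math. 198 (2023).

\bibitem{EM} K.~Eisentr\"ager and T.~Morrison, \emph{Universally and existentially definable subsets of global fields}, Math. Res. Lett. 25 (2018).

\bibitem{EKM} R.~Elman, N.~Karpenko and A.~Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc., 2008.

\bibitem{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem{Fe} A.~Fehm, \emph{Existential definability in $\F_p(t)$}, arXiv:2612.11560.

\bibitem{FrJ} G.~Frey and M.~Jarden, \emph{Approximation theory and the rank of abelian varieties over large algebraic fields}, Proc. London Math. Soc. 28 (1974).

\bibitem{FJ} M.~D.~Fried and M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem{Ja} U.~Jannsen, \emph{Hasse principles for higher-dimensional fields}, Ann. of Math. 183 (2016), arXiv:0910.2803.

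\bibitem{Ko} J.~Koenigsmann, \emph{Defining $\Z$ in $\Q$}, Ann. of Math. 183 (2016), 73--93.

\bibitem{MS} R.~Miller and A.~Shlapentokh, \emph{On existential definitions of c.e. subsets of rings of functions of characteristic $0$}, Ann. Pure Appl. Logic 173 (2022).

\bibitem{Pa} J.~Park, \emph{A universal first-order formula defining the ring of integers in a number field}, Math. Res. Lett. 20 (2013).

\bibitem{PV} H.~Pasten and X.~Vidaux, \emph{Diophantine sets over global function fields}, arXiv:2611.31218.

\bibitem{Po1} B.~Poonen, \emph{Uniform first-order definitions in finitely generated fields}, Duke Math. J. 138 (2007).

\bibitem{Po2} B.~Poonen, \emph{Characterizing integers among rational numbers with a universal-existential formula}, Amer. J. Math. 131 (2009).

\bibitem{Pop} F.~Pop, \emph{Elementary equivalence versus isomorphism}, Invent. Math. 150 (2002).

\bibitem{Ro} A.~Robinson, \emph{Complete theories}, North-Holland, 1956.

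\bibitem{Sa} A.~S\'ark\"ozy, \emph{On sums and products of residues modulo $p$}, Acta Arith. 118 (2005).

\bibitem{Vo} V.~Voevodsky, \emph{Motivic cohomology with $\Z/2$-coefficients}, Publ. Math. IH\'ES 98 (2003).

\end{thebibliography}

\end{document}
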